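# On the Undecidability of Growth for Iterated Monodromy Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether the iterated monodromy group of a postcritically finite polynomial has intermediate or exponential growth. This remains true for polynomials with dendrite Julia set and ten finite postcritical points. The polynomials whose groups grow exponentially cannot even be enumerated.

---

A polynomial $f$ is *postcritically finite* if each critical point has a finite orbit. Loops in the complement of the postcritical set permute the iterated preimages of a base point, and the resulting group of tree automorphisms is the *iterated monodromy group* $\operatorname{IMG}(f)$ [N1].

Bux and Pérez [BP] proved that $\operatorname{IMG}(z^2+i)$ has subexponential growth, as predicted by a conjecture of Nekrashevych on quadratic polynomials. More examples were found in [D+]. In contrast, $\operatorname{IMG}(z^2-1)$ grows exponentially [GZ], as does the group of any postcritically finite polynomial having two bounded Fatou components with intersecting closures (see [HM]). Non-renormalizable polynomials with dendrite Julia set were expected to behave like $z^2+i$, until Hlushchanka and Meyer [HM] found one of higher degree whose group grows exponentially. All of this work is directed at one problem:

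**Problem 1.** Tell from the dynamics of a postcritically finite polynomial $f$ whether $\operatorname{IMG}(f)$ has intermediate or exponential growth.

We show that this problem has no effective solution. Let $\mathcal P$ be the class of polynomials with algebraic coefficients that have exactly ten finite postcritical points and whose finite critical points are strictly preperiodic of local degree $2$ or $4$. Their Julia sets are dendrites.

**Theorem 2.** *No algorithm decides, given $f\in\mathcal P$, whether $\operatorname{IMG}(f)$ has intermediate or exponential growth. Moreover, the set of those $f\in\mathcal P$ for which the growth is exponential is not recursively enumerable.*

Thus no list of finitely checkable sufficient conditions, such as touching Fatou components, can account for all cases of exponential growth. Our polynomials have unbounded degree, so the theorem does not settle the quadratic conjecture.

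The order problem is undecidable in some automaton groups [Gi, BM], but it is decidable for bounded automata [BBSZ], which include the automata of polynomials. The latter leave little room for programming: every generator occurs exactly once as a section, and the cycles of the generators must form a tree. We therefore program the shape of that tree.

As in [BP], growth is governed by the words that never get shorter when split into sections. We build a polynomial for which each such word either carries almost no information or encodes a point of the plane. In the second case, its sections encode the image of that point under a given piecewise affine map. Sections 1 and 2 set up the groups and the growth criterion, Sections 3–6 contain the construction, and Section 7 determines the growth.

Several ideas are borrowed. The encoding of points by averages is due to Kari [K]. Letting each level describe the next one is modeled on [DRS], and computing with commutators goes back to [Ba]. Our counting of tokens is related to Nekrashevych's traverses [N2].

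## 1. The Iterated Monodromy Group of a Machine

Put $\Sigma=\{u,v_1,\dots,v_6\}$. The ten letters in $\{a,b,c\}\cup\Sigma$ will act from the right on a set $X$ of $d$ *sites*. Their permutations are assembled from three kinds of parts.

- A *belt* is a path of sites whose edges are labeled alternately $a$ and $b$. Each of these letters interchanges the ends of its edges. The product $ab$ permutes a belt cyclically, and we describe a belt by listing its sites in this cyclic order. If their number is even, the two ends of the path are opposite in the cycle, and the two end edges carry the same label, which we may choose.
- A *junction* is a $4$-cycle $(p_0\,p_1\,p_2\,p_3)$ of $c$. Its sites, called *ports*, lie on four different belts.
- A *cell* of type $s\in\{c\}\cup\Sigma$ is an extra site that $s$ interchanges with a site on a belt.

**Definition 3.** A *machine* consists of main belts $B_0,\dots,B_m$, together with $m$ junctions, $2m$ side belts, and cells of every type. The $i$-th junction has $p_0$ on $B_{i-1}$, has $p_1$ on $B_i$, and has $p_2,p_3$ on two side belts of its own. Each letter $s$ has a *marked site* $x_s$, and we require:

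- **(M1)** The marked sites, the ports, and the sites where cells are attached are all distinct.
- **(M2)** The ends of $B_0$ are $x_a$ and its port. Both end edges are labeled $b$.
- **(M3)** The ends of $B_m$ are $x_b$ and $x_c$. Both end edges are labeled $a$. In cyclic order, $B_m$ contains its port, $x_b$, $x_c$, $x_u$, $x_{v_1},\dots,x_{v_6}$.

The group $\mathcal G$ of the machine is generated by the ten automorphisms of the tree $X^*$ that have these permutations and the sections
$$a|_{x_a}=a,\qquad b|_{x_b}=b,\qquad c|_{x_c}=c,\qquad c|_{x_r}=r\quad(r\in\Sigma).\tag{1}$$
All other sections are trivial. We have $a^2=b^2=c^4=1$, and $A=\langle\Sigma\rangle$ is an elementary abelian $2$-group commuting with $c$.

To compute sections, put a *token* on each site and read a word from left to right. The letters move the tokens, and the tokens *write* letters according to (1). The token that starts at $x$ writes the section at $x$.

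**Proposition 4.** *From a machine one can compute $f\in\mathcal P$ with $\operatorname{IMG}(f)\cong\mathcal G$.*

Existence is a case of Nekrashevych's theorem on planar kneading automata [N1, Chapter 6]. We include the argument.

*Proof.* The cycles of the ten permutations link the sites into a tree. Hence $\tau=abcuv_1\cdots v_6$ permutes $X$ cyclically. While $\tau^d$ is read, each token writes each letter once. By (M3), a pass along $B_m$ produces $b,c,u,v_1,\dots,v_6$ in this order. So the sections of $\tau^d$ are cyclic shifts of $\tau$.

Identify the free group $\mathbb F$ on our letters with the fundamental group of a plane with punctures $z_s$, so that $\tau$ is the boundary loop. The action on $X$ defines a branched cover, which is again a plane by the Riemann–Hurwitz formula. Taking sections maps the stabilizer of a site to $\mathbb F$. This homomorphism kills the loops around all preimages of punctures except the ten given by (1). It sends the loops around these ten to conjugates of the letters, and the boundary loop to a conjugate of $\tau$. It is onto, since any two sites are joined by a word with trivial section.

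We obtain an isomorphism of free groups of rank ten. By the Dehn–Nielsen–Baer theorem, it comes from an orientation-preserving homeomorphism. This yields a topological polynomial with recursion (1). It fixes the non-critical points $z_a,z_b,z_c$ and sends each $z_r$ to $z_c$.

A postcritically finite topological polynomial with hyperbolic orbifold and no Levy cycle is equivalent to a polynomial [DH, BFH]. A Levy cycle would give a cyclic sequence of non-peripheral conjugacy classes, each a section of the preceding one at a fixed site. The number of letters $a^{\pm1},b^{\pm1},c^{\pm1}$ in a cyclically reduced word cannot increase along this sequence. So one token would write all of them. But a token at $x_s$, for $s\in\{a,b,c\}$, stays there until one of the other two letters is read, and it does not write that letter. Thus at most one of $a,b,c$ occurs, and the section is a power of it. This is a contradiction.

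By Thurston rigidity [DH], we may take $f$ to have algebraic coefficients. To find it, enumerate the postcritically finite polynomials with algebraic coefficients, together with polygonal generating loops and connecting paths. Compute the recursion of each, and stop when it is that of the machine. ∎

**Lemma 5.** *$\mathcal G$ does not have polynomial growth.*

*Proof.* Let $N_k$ be the subgroup acting trivially on the subtree at $x_a^k$. If $p$ is the port on $B_0$, then $a$ acts trivially on the subtree at $x_a^kp$, but not on the subtree at $x_a^k$. Being an iterated monodromy group, $\mathcal G$ is transitive on levels. Hence a conjugate of $a$ lies in $N_{k+1}\setminus N_k$. The chain $N_1<N_2<\cdots$ shows that $\mathcal G$ is not virtually nilpotent, and Gromov's theorem [Gr] applies. ∎

## 2. Group Growth via Tight Words

From now on, a *word* has the form $\alpha_0s_1\alpha_1\cdots s_n\alpha_n$, with $\alpha_i\in A$ and *syllables* $s_i\in\{a,b,c,c^2,c^{-1}\}$. Its *weight* is $n$. The length of a group element is the least weight of a word representing it. Since $A$ is finite, this length has finite balls and gives the usual growth type. Let $\operatorname{gr}$ be its growth function.

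In forming the sections of a word, we multiply adjacent elements of $A$ but never merge syllables. Each syllable is written by exactly one token, so total weight is preserved. A word is *tight* if neither it nor any iterated section has two consecutive syllables that are powers of the same letter and have the identity between them. Factors, inverses and sections of tight words are tight.

The next proposition is a form of Francoeur's criterion [F], which develops those of [BP] and [BPo].

**Proposition 6.** *If the number $\operatorname{tg}(n)$ of elements represented by tight words of weight at most $n$ is subexponential, then $\mathcal G$ has subexponential growth.*

*Proof.* Suppose $\lambda=\lim\operatorname{gr}(n)^{1/n}>1$. Choose $\ell$ and $\varepsilon>0$ with $2\operatorname{tg}(\ell)\operatorname{gr}(\ell)^\varepsilon<\lambda^\ell$. Choose $k$ such that, for every non-tight word of weight $\ell$, the sections at level $k$ have total length at most $\ell-1$.

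Cut a minimal word for an element of length $n$ into $\mu=\lfloor n/\ell\rfloor$ pieces of weight $\ell$ and a remainder. The elements with at most $\varepsilon\mu$ non-tight pieces number at most
$$\operatorname{gr}(\ell)\bigl(2\operatorname{tg}(\ell)\operatorname{gr}(\ell)^\varepsilon\bigr)^\mu .$$
For the others, the sections at level $k$ have total length at most $n-\varepsilon\mu$. An element is determined by these sections and its action on level $k$, so there are at most $\lambda^{n-\varepsilon\mu+o(n)}$ such elements. Both bounds are exponentially smaller than $\lambda^n$, a contradiction. ∎

In this section, $O(1)$ denotes a bound depending only on the machine.

**Observation 7.** Let $(s,s')$ be one of $(a,b)$, $(b,a)$, $(c,a)$.

1. In a tight word, any two $s$-syllables are separated by $s'$.
2. Let $Y\subset X$ contain $x_s$ but not $x_{s'}$. Suppose a tight word has $n$ $s$-syllables and causes $n+O(1)$ departures of tokens from $Y$. With $O(1)$ exceptions, a departing token has written an $s$-syllable during its stay in $Y$, and it writes $s'$ before it returns.

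The first claim holds because only $s'$ moves the token at $x_s$. For the second, there are at least $n-d$ pairs of successive $s$-syllables written by one and the same token. That token writes $s'$ in between. Its first departure after the first syllable has the first property, and its last departure before writing this $s'$ has the second.

A word is *standard* if it is a product of *periods*
$$a\,b\,c^{w_t}\alpha_t,\qquad w_t\in\{1,2,-1\},\quad\alpha_t\in A .$$

**Lemma 8.** *Every section of a tight word is a product of $O(1)$ factors, each of which has weight at most one, is a standard tight word, or is the inverse of a standard tight word.*

*Proof.* Consider any tight word. The letters $a$ and $b$ alternate in it. Let $Y$ consist of $B_0$ and its cells, minus the port. Each $b$ causes one departure from $Y$. If no $c$-syllable lies between two successive letters $b$, the token that departs at the first returns at the second without writing. By Observation 7, this happens $O(1)$ times. Cut the word at these places.

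In each piece, let $n_1,n_2,\dots$ count the $c$-syllables in the successive gaps between letters $a$ and $b$, starting with a gap after $a$. Then $n_1+n_2\le1\le n_2+n_3$, and so on. Hence $n_1,1-n_2,n_3,1-n_4,\dots$ is a non-decreasing sequence of zeros and ones. So after $O(1)$ cuts, the syllables of each piece follow the pattern $abcabc\cdots$ or $acbacb\cdots$.

Inversion interchanges the two patterns, so we may assume the first. By (M3), the site $x_r$ lies on the path $B_m$ between the port and $x_c$, and its $b$-edge points toward $x_c$. Let $Y_r$ be the part of the machine beyond this edge. A token can write $r$ only immediately after departing from $Y_r$. By Observation 7, with $O(1)$ exceptions, its latest syllable is then a power of $c$.

So in each section, all but $O(1)$ of the nontrivial elements of $A$ directly follow a $c$-syllable. Cut the section at the exceptions, and apply the first two paragraphs to it. Pieces with the first pattern are standard apart from their ends. So are the inverses of pieces with the second pattern, once we replace $\alpha c^w$ by $c^w\alpha$. This replacement changes no section. ∎

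When a standard word is read, tokens follow the cyclic order of the belts, and cells merely delay them. Each pass along $B_m$ therefore writes a word $bc^w\alpha$. Consequently, *the sections of a standard tight word are standard apart from their ends.*

**Definition 9.** A standard word is *persistent* if, for every $k$, it has $k$ disjoint occurrences in some standard tight word. Let $\Omega$ be the set of bi-infinite standard words all of whose finite standard factors are persistent. A *child* of a bi-infinite word is a bi-infinite word written by one token.

A token *turns back* at a junction if it passes from a main belt into the side belts and next emerges on the same main belt.

**Lemma 10.** *Every persistent word occurs in a member of $\Omega$. If $W\in\Omega$, then all children of $W$ lie in $\Omega$, and no token turns back while $W$ is read.*

*Proof.* By the pigeonhole principle, a persistent word extends on both sides to a persistent word. This proves the first claim.

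A finite factor of a child occurs in a section of a finite factor of $W$. If the latter has $kd$ disjoint occurrences in a standard tight word, the former has $k$ disjoint occurrences in one of its sections.

Finally, let $Y$ be the part of the machine on the $p_0$-side or on the $p_1$-side of a junction. Each period causes one departure from $Y$. A token that turns back returns without writing. By Observation 7, a factor in which this happens is not persistent. ∎

## 3. Lines and Filters

Let $W=\prod_{t\in\mathbb Z}abc^{w_t}\alpha_t$. A token *arrives* at a site at time $t$ if it is there after the factor $ab$ of period $t$. For $s\in\{c\}\cup\Sigma$, let $O(s)$ be the set of periods in which $s$ has even exponent. In these periods, the cells of type $s$ are idle.

For $O\subset\mathbb Z$, put
$$\theta_O(t)=\begin{cases}t-1,&t\in O,\\ \min\{t'>t: t'\notin O\}-1,&t\notin O,\end{cases}$$
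leaving this undefined if there is no such $t'$. A token that arrives at time $t$ where a cell of type $s$ is attached is ready to move on at the end of period $\theta_{O(s)}(t)+1$. We call $O$ *sparse* if it contains no two consecutive integers. In that case $\theta_O$ is the product of the transpositions $(t-1,\,t)$ for $t\in O$. Maps of $\mathbb Z$ are composed from right to left.

A *line* is a stretch of a belt, taken in cyclic order, with cells attached at some inner sites. Its *transit map* $T$ is defined as follows: the token on its first site at the end of period $t$ arrives at its last site at time $T(t)$. If the cells have types $s_1,\dots,s_n$, then
$$T=\theta_{O(s_n)-e_n}\cdots\theta_{O(s_1)-e_1}+\ell .\tag{2}$$
Here the *offset* $e_j$ is the distance of the $j$-th cell from the start plus $j-1$, and the *length* $\ell$ is the number of steps plus $n$. Any values with $e_1\ge1$, $e_{j+1}\ge e_j+2$ and $\ell\ge e_n+2$ can be realized. A line without cells is *plain*.

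Fix an odd integer $Q\ge5$, and put
$$P=Q^2-1,\qquad H=P/2,\qquad M=PQ .$$
Note that $\gcd(P,Q)=1$, that $H\ge 2Q$, and that $QH\equiv H\pmod P$. A quantity is *small* if it is bounded by an absolute polynomial in $Q$. A map is *periodic* if it is a bijection of $\mathbb Z$ commuting with translation by $M$. A line *performs* $\varphi$ if its transit map is $\varphi+\ell$ with $\ell\in M\mathbb Z$. For periodic maps, concatenating lines composes the maps they perform.

A *filter* is a junction together with its side belts. The side belt at $p_3$ will always have $H$ sites and no cells. Let $T$ be the transit map of the other side belt, from $p_2$ to $p_2$.

**Lemma 11.** *Suppose no token turns back at a filter. Then there is a map $\chi:\mathbb Z\to\{\mathsf L,\mathsf R\}$ such that $\chi(T(t+H))=\chi(t)$ wherever defined, and such that the exponents obey the following table:*

| $(\chi(t-H),\chi(t))$ | $\mathsf{LL}$ | $\mathsf{RR}$ | $\mathsf{RL}$ | $\mathsf{LR}$ |
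|---|---|---|---|---|
| $w_t$ | $1$ | $-1$ | $2$ | $\pm1$ |

*Proof.* Color a token during its stay in the filter by $\mathsf R$ if it enters at $p_0$ or leaves at $p_1$, and by $\mathsf L$ if it enters at $p_1$ or leaves at $p_0$. Tokens that never enter or leave get the color $\mathsf R$. Let $\chi(t)$ and $\chi'(t)$ be the colors arriving at $p_2$ and $p_3$ at time $t$. The syllable $c^w$ moves $p_i$ to $p_{i+w}$. Therefore:

- $w_t=1$ forces $\chi'(t)=\mathsf L$;
- $w_t=-1$ forces $\chi(t)=\mathsf R$;
- $w_t=2$ forces $\chi(t)=\mathsf L$ and $\chi'(t)=\mathsf R$.

In each case, the token placed on $p_3$ has color $\chi(t)$ and the token placed on $p_2$ has color $\chi'(t)$. Hence $\chi'(t)=\chi(t-H)$, and both claims follow. ∎

The free sign in the last column will be our source of exponential growth. It is available only if $\chi$ is not constant, and a non-constant $\chi$ restricts $T$.

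Given a line performing $\varphi$ and a number $0\le e<P$, let $\mathcal F(\varphi,e)$ be the filter whose side belt at $p_2$ consists of $e$ plain steps, then this line, then at most $P$ further plain steps. Choose these last steps so that $T(t)=\varphi(t+e)+\ell'$ with $e+\ell'\equiv H\pmod P$. If $\chi$ has period $P$, Lemma 11 gives
$$\chi(\varphi(t)+H-e)=\chi(t+H-e).\tag{3}$$
To *test* $\varphi$ is to include all $P$ filters $\mathcal F(\varphi,e)$ in the machine.

## 4. Legal Words

For $r\in\Sigma$, define bits by setting $y_r(k)=1$ if and only if $kP\in O(r)$. Write $y=y_{v_1}$. Fix a set $\mathcal C$ of triples of integers in $[0,2Q)$. The constant $\Delta\in M\mathbb Z$ will be chosen shortly.

**Definition 12.** A bi-infinite standard word is *legal* if, after a shift of time, it satisfies:

- **(L1)** $w_t=2$ on $P\mathbb Z$, $w_t=\pm1$ on $H+P\mathbb Z$, and $w_t=1$ elsewhere.
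- **(L2)** $O(u)+M=O(u)$ and $O(v_{j+1})=O(v_j)+\Delta$, and all these sets lie in $H\mathbb Z$.
- **(L3)** $O(u)\cap P\mathbb Z=M\mathbb Z$.
- **(L4)** $y(nQ+i)+y(nQ+j)+y(nQ+k)=1$ for all $n\in\mathbb Z$ and $(i,j,k)\in\mathcal C$.

We always index legal words in this way. Let $\gamma_t$ be the $3$-cycle $(\theta_{\{t+1\}}\theta_{\{t\}})^2$ on $\{t-1,t,t+1\}$. For a set $U$ within one residue class mod $P$, put $\gamma_U=\prod_{t\in U}\gamma_t$. Then
$$(\theta_{P\mathbb Z+1}\theta_O)^2=\gamma_{O\cap P\mathbb Z}\qquad\text{for }O\subset H\mathbb Z.\tag{4}$$

**Lemma 13.** *Let $\pi$ be periodic with displacement at most $B$. There is a line, with cells of types $c$ and $u$ and of length polynomial in $Q$ and $B$, that performs $\pi$ for all words satisfying (L1)–(L3).*

*Proof.* Put $\sigma_i=\theta_{i+M\mathbb Z}$. By (2), lines of small length perform $\theta_{P\mathbb Z+e}$ and $\theta_{O(u)+e}$ for any $e$. By (4), we obtain $(\sigma_{e+1}\sigma_e)^2=\sigma_e\sigma_{e+1}$, and by telescoping every product $\sigma_i\sigma_j$. The map
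$$\theta_{P\mathbb Z}=\sigma_0\sigma_P\cdots\sigma_{(Q-1)P}$$
has an odd number of factors. So we obtain each $\sigma_i$ with small length. Plain lines perform translations. Finally, $\pi$ has at most $2BM$ inversions modulo $M$, so it is a translation composed with at most that many maps $\sigma_i$. ∎

We call these lines *control lines*. Choose a small $\ell_0\in M\mathbb Z$ bounding their length for $B=3M$, and put $\Delta=2\ell_0+4M$.

**Observation 14.** Assume (L1)–(L3), and put $O=O(v_1)-\Delta$. Let $V_1,\dots,V_n$, with $n\le6$, be maps of the form $\theta_{O-e_k}\cdots\theta_{O-e_1}$, where $0\le e_i<2M$ and $e_{i+1}\ge e_i+2$. Let each of $\pi_0,\dots,\pi_n$ be a product of two periodic maps of displacement at most $3M$. Then a line of small length performs
$$\pi_nV_n\cdots\pi_1V_1\pi_0 .$$
Indeed, $O(v_j)-j\Delta=O$. So we use cells of type $v_j$ at offsets $j\Delta+e_i$ for $V_j$, and fit the control lines in between.

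We now list the filters of our machine. The first has $T(t)=t+H$. Next come the *clock filters* $\mathcal F(\theta_{O(c)-k},0)$ for $1\le k\le P-2$. The remaining filters test the following maps. The lines for each item are designed under the assumptions stated there.

- **(T1)** The maps $\theta_{O(u)-2M}\,\theta_{O(u)-M}$ and $\theta_{O(v_{j+1})-M-\Delta}\,\theta_{O(v_j)-M}$ for $1\le j\le5$.
- **(T2)** The maps $(\theta_{P\mathbb Z+e}\,\theta_O)^2$, for $O=O(u)$ and $O=O(v_1)-M$, and for all residues $e$ mod $P$ with $e\pm1\notin H\mathbb Z$. Here we assume (L1) and the equations in (L2). For the second choice of $O$, the second factor $\theta_O$ uses a cell of type $v_2$.
- **(T3)** The map $\zeta_{P\mathbb Z}^{\,Q-1}\prod_{j=0}^{Q-1}\zeta_{U+jP}$, where $U=O(u)\cap P\mathbb Z$ and
$$\zeta_U=\gamma_U\gamma_{U+2}\cdots\gamma_{U+Q-3}.$$
Here we assume (L1) and (L2), and use (4). Note that $\zeta_U$ is a product of disjoint $Q$-cycles, one for each element of $U$.
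- **(T4)** For each $(i,j,k)\in\mathcal C$, the map
$$\gamma_{M\mathbb Z}^{-1}\,(\sigma_1\theta_{O-iP})^2(\sigma_1\theta_{O-jP})^2(\sigma_1\theta_{O-kP})^2 ,$$
with $O=O(v_1)-\Delta$. Here we assume (L1)–(L3) and use Observation 14.

The number of filters and the lengths of their side belts are small.

**Proposition 15.** *Let $W\in\Omega$. If $W$ contains $c^2$, then $W$ is legal. Otherwise, $w_{t+H}=w_t$ for all $t$.*

*Proof.* Lemmas 10 and 11 apply to every filter. For the first filter, $\chi$ has period $P$. So on each residue class mod $H$, the exponents are all $1$, or all $-1$, or every second one is $2$. This settles the case without $c^2$. In each of the three situations, the table determines $\chi$ on the class from the exponents. Hence *all filters have the same $\chi$*.

Suppose $w_t=2$, and shift time so that $t=0$. Then $\chi(0)=\mathsf L$ and $\chi(H)=\mathsf R$. Since $\theta_{O(c)-k}(-k)=-k-1$, equation (3) for the clock filters gives
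$$\chi(H-k-1)=\chi(H-k)\qquad(1\le k\le P-2).$$
Thus $\chi=\mathsf R$ exactly on $H+P\mathbb Z$, which proves (L1). Equation (3) now shows that every tested map satisfies $\varphi(t)\equiv t\pmod P$ wherever it is defined.

Write a map from (T1) as $\theta_{O'}\theta_O$, and let $t\in O$. Then $\theta_{O'}(t-1)$ is undefined or congruent to $t$. Either way, $t\in O'$ and $t-1\notin O'$. So $O\subset O'$, and $O$ is sparse. Conversely, let $t\in O'$. The tested map sends $\theta_O(t)\in\{t-1,t,t+1\}$ to $t-1$. Hence $\theta_O(t)=t-1$, that is, $t\in O$. This proves the equations in (L2), and that the sets involved are sparse.

The maps in (T2) have displacement less than $P$, so they are trivial. For sparse sets $O,O'$ with $t\in O$ and $t+1\in O'$, we have
$$\theta_{O'}\theta_O(t-1)=t+1>\theta_O\theta_{O'}(t-1).$$
Hence no element of $O(u)$ or $O(v_1)$ is congruent to $e\pm1$ for an $e$ listed in (T2). Since $H>4$, this excludes every residue outside $H\mathbb Z$, and (L2) follows.

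Let $U$ consist of $\mu$ residue classes mod $M$. The map in (T3) is $\zeta_{P\mathbb Z}^{\mu-1}$, and it too must be trivial. As $0\le\mu\le Q$, we get $\mu=1$. A shift by a multiple of $P$ gives (L3).

The map in (T4) is a product of powers of the cycles $\gamma_{nM}$. Up to a fixed shift of $n$, the exponent is
$$y(nQ+i)+y(nQ+j)+y(nQ+k)-1 .$$
It must be divisible by $3$, which proves (L4). ∎

**Observation 16.** For every legal word, whether in $\Omega$ or not, all tested maps are trivial, and the maps $\theta_{O(c)-k}$ of the clock filters fix $P\mathbb Z$ pointwise. So for each filter, $T$ is a bijection that does not depend on the legal word, commutes with translation by $P$, and maps $P\mathbb Z$ onto $H+P\mathbb Z$.

## 5. Children of Legal Words

The free signs in (L1) interchange tokens inside the filters. We will arrange that they only interchange tokens that are about to write the same data. The *twin classes*
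$$C_i=\{iQ+jP:0\le j<Q\},\qquad i\in\mathbb Z,$$
partition $\mathbb Z$, and $C_i+Q=C_{i+1}$.

**Lemma 17.** *Fix a filter and a direction of passage. There are two control lines of small length, one to be placed before the filter and one after it, and a small $\ell\in M\mathbb Z$, with the following property. For every legal word, all tokens pass through, and the combined transit map sends each $C_i$ onto $C_i+\ell$.*

*Proof.* First suppose that all free signs are $+1$. Following the tokens by means of Observation 16, we find that a token entering at time $t$ leaves on the opposite side at time $\rho(t)$. From $p_0$ to $p_1$,
$$\rho(t)=\begin{cases}T(t)+H,&t\in P\mathbb Z,\\ t,&\text{otherwise.}\end{cases}$$
From $p_1$ to $p_0$,
$$\rho(t)=\begin{cases}t+H,&t\in P\mathbb Z,\\ T(t),&T(t)\in P\mathbb Z,\\ T(t)+H,&\text{otherwise.}\end{cases}$$
Both maps are bijections of small displacement that commute with translation by $P$.

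A sign $w_s=-1$ at $s\in H+P\mathbb Z$ interchanges the further routes of two tokens in each direction. In the first direction, these entered at times $T^{-1}(s)$ and $s$. In the second, they entered at times $s-H$ and $s$. No token meets a second free sign at the junction before leaving. So in general the passage is $\rho\psi$, where $\psi$ is a product of some of the transpositions
$$(t_1+kP,\ t_2+kP),\qquad k\in\mathbb Z,$$
for fixed small $t_1\not\equiv t_2\pmod P$.

Choose a periodic $\pi$ of small displacement with
$$\pi(kQ)=t_1+kP,\qquad \pi(kQ+P)=t_2+kP\qquad(0\le k<Q).$$
This is possible because the $2Q$ arguments, and likewise the $2Q$ values, are distinct mod $M$. Then $\pi^{-1}\psi\pi$ preserves every twin class. Let the two control lines perform $\pi$ and $\pi^{-1}\rho^{-1}$. ∎

Next we determine what the tokens write. Assign the seven numbers $i_r\in\{Q-7,\dots,Q-1\}$ bijectively to the letters $r\in\Sigma$; from now on $Q\ge7$.

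**Lemma 18.** *For each $r\in\Sigma$ there is a line of small length through $x_r$ that performs the identity for every legal word and has the following property. The token entering at time $t$ writes $r$, except in these two cases:*

- *$t\in C_{nP}$ and $y(nQ+i_r+\Delta/P)=1$ for some $n$;*
- *$t\in C_{nP+H}$ and $y(nQ+i_r+\Delta/P)=0$ for some $n$.*

*Proof.* Let $O=O(v_1)-\Delta$ and $V=\theta_{O-2(Q-1)}\cdots\theta_{O-2}\theta_O$. Then $V$ is the product of the transpositions $(t-2j-1,\,t-2j)$ with $t\in O$ and $0\le j<Q$. Since $H\ge2Q$, these pairs are disjoint even when $t$ ranges over all of $H\mathbb Z$.

Choose a periodic $\pi$ of displacement at most $2M$ with
$$\pi(jP)=i_rP-2j-1,\qquad\pi(jP+QH)=i_rP-2j\qquad(0\le j<Q).$$
Let $\kappa$ interchange $t$ and $t+QH$ for every $t\in P\mathbb Z$, and put $\eta=\kappa\pi^{-1}V\pi$. If $nM+i_rP\in O$, then $\eta$ fixes $C_{nP}$ and $C_{nP+H}$ pointwise. Otherwise it interchanges these two classes. As $n$ varies, these classes partition $H\mathbb Z$.

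By Observation 14, a line performs
$$\pi^{-1}V(\pi\kappa)(\kappa\pi^{-1})V\pi=\mathrm{id}.$$
Let $x_r$ be the site between the control lines for $\kappa\pi^{-1}$ and $\pi\kappa$. The token entering at time $t$ arrives there at a time congruent to $\eta(t)$ mod $M$. It fails to write $r$ exactly if the exponent of $c$ is then even, that is, if $\eta(t)\in P\mathbb Z$. ∎

We can now assemble the machine. Arrange the filters in a row, and surround each by the control lines of Lemma 17 for both directions. Each inner main belt consists of its two ports and four such lines.

On $B_0$, join the outgoing control line to the incoming one by a plain line. On $B_m$, start at $x_c$ with the seven lines of Lemma 18, in the order $u,v_1,\dots,v_6$. Continue with the control line leading to the port and the one leaving it, and return to $x_c$ by a plain line.

Give both plain lines small lengths divisible by $Q$. Since $Q$ is odd, we can choose them so that both belts have an even number of sites. We also make them long enough to contain the site opposite the port of $B_0$ and the site opposite $x_c$, respectively. These sites are $x_a$ and $x_b$. Conditions (M1)–(M3) hold.

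For a legal word, a full lap from $x_c$ to $x_c$ now translates every twin class by the same small multiple of $Q$. Hence there is an absolute even constant $N$, independent of $\mathcal C$, such that this multiple is at most $Q^N$. Insert a plain line between two control lines on $B_1$ to make it exactly
$$D=Q^N.$$
Then $D\equiv1\pmod P$, and $E=D/Q$ is odd.

Let $\ell_r\in M\mathbb Z$ be the time from $x_c$ to the start of the line for $r$. Put
$$o_r=(\Delta+\ell_r)/M,\qquad z_r(n)=y\bigl((n+o_r)Q+i_r\bigr).$$
The numbers $o_r$ do not depend on $\mathcal C$.

**Proposition 19.** *Let $W$ be legal. Every token that arrives at $x_c$ writes a child $W'$. When suitably indexed, $W'$ is standard and satisfies (L1), its sets $O'(r)$ lie in $H\mathbb Z$, and there is an integer $n$ such that for all $k$ and $r$,*
$$kP\in O'(r)\iff z_r(n+kE)=1,$$
$$kP+H\in O'(r)\iff z_r\bigl(n+kE+\tfrac{E-1}2\bigr)=0 .$$

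*Proof.* The lap map is a bijection of $\mathbb Z$. So the token arrives at $x_c$ at times $t_j\in C_{i+jE}$, for $j\in\mathbb Z$ and some fixed $i$. On the $j$-th lap it writes a period $abc^{w_{t_j}}\alpha'_j$.

We have $t_j\equiv iQ+j\pmod P$. Choose the indexing so that $t_0\in P\mathbb Z$. Then $i=nP$ for some $n$, and (L1) holds for $W'$. Moreover,
$$t_{kP}\in C_{(n+kE)P},\qquad t_{kP+H}\in C_{(n+kE+(E-1)/2)P+H}.$$
Now apply Lemma 18. ∎

## 6. Affine Systems

An *affine system* is a finite family of disjoint closed unit squares $S_q\subset\mathbb R^2$ with integer corners, together with rational affine maps $F_q$ of the plane. It is *immortal* if there is an infinite sequence
$$\xi_i\in S_{q_i},\qquad \xi_{i+1}=F_{q_i}(\xi_i)\qquad(i\ge0).$$
Otherwise it is *mortal*.

**Theorem 20** (Kari [K]; see also [AK]). *It is undecidable whether an affine system is immortal.*

Fix an affine system. Let $L$ be a common denominator of its coefficients. Code the pairs $(q,\omega)$, where $\omega$ is a corner of $S_q$, by strings of $K$ bits.

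The $n$-th *row* of $y$ is the string $y(nQ),\dots,y(nQ+Q-1)$. We want it to contain a *record* consisting of:

- a pair $(q_n,\omega_n)$, coded by the first $K$ bits;
- a second such pair $(q'_n,\omega'_n)$;
- a counter $\nu_n\in\{0,\dots,D-1\}$;
- a carry $h_n\in L^{-1}\mathbb Z^2$ with $\|h_n\|_\infty\le D^2$.

The last seven bits of a row hold the values of the sequences $z_r$. Put $o=o_{v_1}$. We impose the following rules.

- **(R1)** The indices $q_n=q$ and $q'_n=q'$ are constant, $\nu_{n+1}\equiv\nu_n+1\pmod D$, and $\omega'_{n+1}=\omega'_n$ unless $\nu_n=D-1$.
- **(R2)** $h_{n+1}=h_n+F_q(\omega_n)-\omega'_n$.
- **(R3)** We have $z_u(n-o)=1$ if and only if $\nu_n<E$. If $i=\lfloor\nu_n/E\rfloor<K$, then $z_{v_1}(n-o)$ is bit number $i$ of the code of $(q',\omega'_n)$. Bits are numbered from $0$.

A run of $D$ rows with counters $0,\dots,D-1$ is an *epoch*.

The bit $z_{v_1}(n-o)$ lies in row $n$. The bit $z_u(n-o)$ lies in row $n-o+o_u$, whose counter determines $\nu_n$. So the validity of the records and all three rules can be checked by one Boolean circuit applied to pairs of consecutive rows. The rules involve only arithmetic with numbers of $O(\log D)$ bits. Hence the circuit has size $(\log D)^{O(1)}$, with constants depending on the affine system.

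As in [S], a circuit translates into equations of the form $x+x'+x''=1$, with a bounded number of auxiliary bits per gate. The equation $x+x+x'=1$ provides the constants $0$ and $1$, and $x+\bar x+0=1$ provides negation. The equations
$$z+p+\bar x=1,\qquad z+p'+\bar x'=1,\qquad x+p'+p''=1$$
are solvable for $p,p',p''$ exactly if $z=x\wedge x'$.

Since $\log D=N\log Q$, for large $Q$ the record, the auxiliary bits and the last seven bits fit into one row. Fix such a $Q$, also large enough for the bound on the carry in Lemma 22 below. It can be computed from the affine system. Let $\mathcal C$ be the resulting set of equations. Then (L4) implies (R1)–(R3). Conversely, any records and sequences $z_r$ obeying these rules can be completed to a sequence $y$ satisfying (L4).

This completes the definition of the machine.

**Lemma 21.** *If some word in $\Omega$ contains $c^2$, the affine system is immortal.*

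*Proof.* Such a word $W$ is legal by Proposition 15. By Proposition 19, it has a child $W'$ containing $c^2$. This child lies in $\Omega$ by Lemma 10, so it is legal too.

Change the integer $n$ of Proposition 19 by a multiple of $E$ so that $W'$ is indexed as in Definition 12. Then $z_u(n)=1$, so $\nu_{n+o}<E$. Bit $i$ in row $k$ of $W'$ is $z_{v_1}(n+kD+iE)$. For fixed $k$ and $0\le i<Q$, the rows $n+o+kD+iE$ of $W$ lie in one epoch, and their counters are $\nu_{n+o}+iE$. By (R3), row $k$ of $W'$ therefore begins with the code of the pair $(q',\omega')$ of that epoch. So *the consecutive rows of $W'$ list the second pairs of the consecutive epochs of $W$.*

Iterate this to get words $W^0=W,W^1,W^2,\dots$, and let $q_i$ be the constant first index of $W^i$. Take $\ell$ consecutive rows of $W^k$. They correspond to $\ell$ consecutive epochs of $W^{k-1}$, whose rows correspond to consecutive epochs of $W^{k-2}$, and so on. Let $\xi_i$ be the average of $\omega$ over the resulting interval of rows in $W^i$.

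Then $\xi_i\in S_{q_i}$ by convexity. Summing (R2) over the interval gives
$$\|F_{q_i}(\xi_i)-\xi_{i+1}\|_\infty\le 2D^2/\ell\qquad(i<k).$$
Let $k$ and $\ell$ tend to infinity. By compactness, we obtain an infinite orbit. ∎

**Lemma 22.** *Suppose the affine system is immortal. For every $k$ there are nonempty sets $\mathcal W_0,\dots,\mathcal W_k$ of legal words such that each $\mathcal W_i$ is closed under changing the free signs in (L1), and for $i<k$ all children of words in $\mathcal W_i$ lie in $\mathcal W_{i+1}$.*

*Proof.* Let $\xi_i\in S_{q_i}$ be an infinite orbit. For $\xi\in S_q$, the vector
$$\omega_n(\xi)=\lfloor(n+1)\xi\rfloor-\lfloor n\xi\rfloor$$
is a corner of $S_q$, where floors are taken coordinatewise. We define sequences $y^k,y^{k-1},\dots,y^0$ in this order. With each $y^i$ we associate
$$y^i_{v_j}(l)=y^i\bigl(l-(j-1)\Delta/P\bigr),\qquad y^i_u=\text{the indicator of }Q\mathbb Z .$$

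The $n$-th record of $y^i$ has the pairs $(q_i,\omega_n(\xi_i))$ and $(q_{i+1},\omega_{\lfloor n/D\rfloor}(\xi_{i+1}))$, and the counter $n\bmod D$. Its carry is defined by (R2) and $h_0=0$. The partial sums of $F_{q_i}(\omega_n)$ and of $\omega'_n$ both equal $n\xi_{i+1}+O(D)$, with a constant depending only on the affine system. So $\|h_n\|_\infty\le D^2$ for large $Q$.

For $i=k$, choose any sequences $z_r$ obeying (R3). For $i<k$, put
$$z_r(n-o)=y_r^{i+1}\bigl(\lfloor n/E\rfloor\bigr)\qquad(r\in\Sigma).$$
This also obeys (R3), since $\lfloor n/E\rfloor=Q\lfloor n/D\rfloor+\lfloor\nu_n/E\rfloor$. Finally, fill in the auxiliary bits.

Let $\mathcal W_i$ consist of the standard words that, when suitably indexed, satisfy (L1) and $O(r)\subset H\mathbb Z$, and for which there are integers $l,l'$, independent of $r$, such that
$$jP\in O(r)\iff y^i_r(j+l)=1,\qquad jP+H\in O(r)\iff y^i_r(j+l')=0 .$$
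A shift of time by a multiple of $P$ makes $l=0$, and then (L1)–(L4) hold. Any token that writes a child arrives at $x_c$, so Proposition 19 gives the claim about children. ∎

## 7. Growth in $\mathcal G$

**Theorem 23.** *Let $\mathcal G$ be the group of the machine built from an affine system. If the system is immortal, $\mathcal G$ has exponential growth. If it is mortal, $\mathcal G$ has intermediate growth.*

*Proof.* Suppose the system is immortal. Given $n$, apply Lemma 22 with $k=3nP$, and fix a word in $\mathcal W_0$. Its periods $0,\dots,nP-1$ contain $n$ free signs. Varying them gives $2^n$ words of weight $3nP$. We claim that these represent distinct elements.

Suppose two of them represent the same element. Cancel their common beginning up to the first differing sign. We get an equation
$$cZ=c^{-1}Z'$$
in $\mathcal G$ between two factors of words in $\mathcal W_0$.

Now consider a factor of a word in $\mathcal W_i$, with $i<k$, that begins with $c^{\pm1}$. Its section at $x_c$ begins with the same syllable and is a factor of a word in $\mathcal W_{i+1}$. If the factor has a second syllable, that syllable is $a$, and the token at $x_c$ does not write it. So the weight drops. If there is no second syllable, the section is exactly $c^{\pm1}$.

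Taking sections at $x_c^k$ therefore turns our equation into $c=c^{-1}$. This is false, since $c$ has a $4$-cycle on $X$. Thus $\operatorname{gr}(3nP)\ge2^n$, and the growth is exponential.

Now suppose the system is mortal. By Lemma 21 and Proposition 15, every word in $\Omega$ has odd exponents and satisfies $w_{t+H}=w_t$. By Lemma 10, none of the finitely many standard words of $H+1$ periods that violate these conditions is persistent. Hence a standard tight word has only $O(1)$ violations. In particular, there are only polynomially many possibilities for its sequence of exponents.

Consider the sections of a standard tight word. Apart from their ends, they are again standard and tight, so the preceding bound applies to their exponents. A token passing $x_r$ writes $r$ unless the current exponent is $2$, and that exponent occurs only $O(1)$ times. So all but $O(1)$ periods of a section have $\alpha_t=uv_1\cdots v_6$. Thus only polynomially many words occur as sections of standard tight words of weight at most $n$.

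An element is determined by its $d$ sections and its permutation of $X$. Hence standard tight words of weight at most $n$ represent only polynomially many elements. By Lemma 8, the same holds for all tight words. Proposition 6 shows that $\mathcal G$ has subexponential growth, and Lemma 5 shows that the growth is not polynomial. ∎

*Proof of Theorem 2.* The machine is computable from the affine system. By Proposition 4, so is a polynomial $f\in\mathcal P$ with $\operatorname{IMG}(f)\cong\mathcal G$. Theorems 20 and 23 give the first claim.

By compactness, the lengths of orbits in a mortal system are bounded. Any proposed bound can be verified by linear programming. So the mortal systems are recursively enumerable, and by Theorem 20 the immortal ones are not. The second claim now follows from Theorem 23. ∎

**Remark 24.** The word problem in these groups is solvable, so exponential growth is an arithmetical statement. By the second claim of Theorem 2, for every recursively axiomatized theory that proves only true arithmetical statements, there is some $f\in\mathcal P$ whose group has exponential growth although the theory does not prove it.
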